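\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Lm}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\HF}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}

\begin{document}
\title{Sequential Weak Approximation of Sobolev Maps\\ and the Hurewicz Homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it Let $N$ be a closed Riemannian manifold, and let $s>0$ and $p\geq1$ be such that $n=sp\geq 2$ is an integer. We prove that smooth maps are sequentially weakly dense in $W^{s,p}(\B^m,N)$, for every $m$, if $\Pi_n(N)$ is finite or, more generally, if the Hurewicz homomorphism in degree $n$ has finite kernel. R. Hardt and T. Rivi\`ere had obtained the case $W^{2,2}(\B^5,\sS^3)$. Conversely, for simply connected $N$, weak density fails in all dimensions $m>n$ at the first $n$ for which this kernel is infinite. This decides the problem at every integer $sp\geq2$ for spheres, projective spaces and compact Lie groups. It also shows that a simply connected target has weak density at all these exponents exactly when its rational cohomology is an exterior algebra on generators of odd degree. The main estimate bounds the mass of a connection of the singularities linearly by the energy. It comes from counting, at all dyadic scales, the $n-1$ dimensional faces of a grid on which the map oscillates.}

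\medskip
\noindent{\bf Math. Class.} 58D15, 46E35, 49Q15, 55P62.

\tableofcontents

\section{Introduction}
We begin with the general approximation problems and what is known about them. Throughout, $N\subset\R^\ell$ is a connected compact Riemannian manifold without boundary, $\B^m$ is the open unit ball of $\R^m$, and, for $0<s<\infty$ and $1\leq p<\infty$,
$$
W^{s,p}(\B^m,N)\ =\ \{v\in W^{s,p}(\B^m,\R^\ell)\ :\ v(x)\in N\ \mbox{for a.e. }x\}\ .
$$

\subsection{Strong Approximation}
Smooth maps are strongly dense in this space if $sp\geq m$ \cite{SU}, \cite{BN}. If $sp<m$, they are strongly dense exactly when $\Pi_{[sp]}(N)=0$, while maps that are smooth off finitely many planes of codimension $[sp]+1$ are dense for every $N$. These results are due to F. Bethuel \cite{Be1} for $s=1$ (see F. Hang and F. H. Lin \cite{HL1} for general domains), to P. Bousquet, A. Ponce and J. Van Schaftingen \cite{BPV2} for integer $s$, to H. Brezis and P. Mironescu \cite{BM1} for $s<1$, and to A. Detaille \cite{D1} for the remaining $s$.

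\subsection{Sequential Weak Approximation}
Call $v\in W^{s,p}(\B^m,N)$ {\it weakly approximable} if it is the a.e. limit of a sequence in $\mathcal C^\infty(\overline{\B^m},N)$ that is bounded in $W^{s,p}$. For $p>1$ this means that $v$ is the weak limit of a sequence of smooth maps. We say that {\it weak density} holds if every $v$ is weakly approximable. We will be concerned with the case
$$
n\ =\ sp\ \in\ \{2,3,\dots\}\ ,\qquad m>n\ .
$$
Apart from the consequences of strong density, the closest positive results are the following.
\begin{itemize}
\item[(1)] Weak density holds when $N$ is $n-1$ connected, by \cite{Be1} and \cite{Hj} for $s=1$, and by \cite{BPV1} for $s\geq1$.
\item[(2)] It holds in $W^{1,2}$ for a wider class of targets, not all simply connected \cite{PR}.
\item[(3)] It holds in $W^{2,2}(\B^5,\sS^3)$, where $\Pi_4(\sS^3)\simeq\Z_2$. This is the theorem of Hardt and Rivi\`ere \cite{HR}. Their proof differentiates a normal framing of a level surface and thus needs two derivatives, so it does not apply to $W^{1,4}(\B^5,\sS^3)$.
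\end{itemize}
It is asked in \cite{HR} whether weak density holds in $W^{k,p}(\B^m,N)$ for all $N$ and all integers $k,m\geq1$, $p\geq2$. Bethuel \cite{Be2} found that it fails in $W^{1,3}(\B^4,\sS^2)$. Detaille and Van Schaftingen \cite{DV} then proved, for $s\geq1$, that it fails for $N=\sS^{2k}$ and $n=4k-1$, and that it fails at every $n\geq2$ for a suitable target with infinite fundamental group. They also single out the finiteness of $\Pi_4(\sS^3)$ as the key feature of (3). Recently G. Canevari and G. Orlandi \cite{CO} characterized the weakly approximable maps in $W^{1,n}(\B^{n+1},N)$, when $\Pi_1(N)$ acts trivially on $\Pi_n(N)$, by the finiteness of a relaxed flat norm of their singularities. To get weak density from such a criterion, one still has to bound that norm.

\subsection{The Hurewicz Condition}
Our hypothesis on the target is:
\begin{itemize}
\item[$(\mathrm H_n)$] {\it For some finite connected covering $\hat N$ of $N$, the Hurewicz homomorphism $\Pi_n(\hat N)\to H_n(\hat N;\Z)$ has finite kernel.}
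\end{itemize}
It holds whenever $\Pi_n(N)$ is finite, whatever the lower homotopy groups are, and whenever $N$ is $n-1$ connected. Conditions of this type are familiar from the description of singularities by differential forms \cite{BCDH}.

\medskip
\noindent{\bf Theorem \ref{WD}.} {\it If $n=sp\geq2$ is an integer and $N$ satisfies $(\mathrm H_n)$, then weak density holds in $W^{s,p}(\B^m,N)$ for every $m$.}
\medskip

For the converse, suppose that $\Pi_1(N)$ is finite, and let $\tilde N$ be the universal covering. Choose a minimal set of homogeneous generators of the graded commutative algebra $H^*(\tilde N;\Q)$, and let $n_0+1$ be the lowest degree of a relation among them. Put $n_0=\infty$ if there is no relation, that is, if $H^*(\tilde N;\Q)$ is an exterior algebra on generators of odd degree.

\medskip
\noindent{\bf Theorem \ref{FR}.} {\it Suppose that $\Pi_1(N)$ is finite, $n=sp\geq2$ is an integer, and $m>n$. Weak density in $W^{s,p}(\B^m,N)$ holds if $n<n_0$ and fails if $n=n_0$.}
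\medskip

So, among targets with finite fundamental group, the question of \cite{HR} has a positive answer exactly for those with $n_0=\infty$. For the classical targets every exponent is decided.

\medskip
\noindent{\bf Corollary \ref{list}.} {\it Let $n=sp\geq2$ be an integer and $m>n$. For the following targets, weak density in $W^{s,p}(\B^m,N)$ fails in the listed case and holds in all others.}
$$
\begin{array}{c|c|c|c|c|c}
N&\sS^k,\ \R\mathbb P^k&\mathbb{CP}^k&\mathbb{HP}^k&\mathbb{OP}^2&\mbox{Lie group}\\ \hline
\mbox{failure}&k\mbox{ even},\ n=2k-1&n=2k+1&n=4k+3&n=23&\mbox{never}
\end{array}
$$

The failure for even spheres with $s\geq1$ is the result of \cite{Be2} and \cite{DV} quoted above. We do not know whether $(\mathrm H_n)$ is necessary at each single $n>n_0$ for a general simply connected target. We do not treat $sp=1$, or domains other than the ball.

\subsection{Connection Mass}
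As in \cite{HR}, we first approximate strongly by a map $u$ with simple singularities, then find a connection for them, and finally cancel them along it. On a fine cubical grid, the singularities are recorded by the obstruction cocycle $S_u$, which has degree $n+1$ and values in $\Pi_n(N)$. A {\it connection} is an $n$ cochain $a$ with $\delta a=S_u$. Its dual is an $m-n$ chain whose boundary, relative to the boundary of the domain, is the chain of singularities. Theorem \ref{SC} (Singularity Cancellation) removes the singularities at a cost proportional to the mass of this chain.

The principal step is Theorem \ref{MB} (Mass Bound), which gives a connection whose mass is controlled by the energy. For maps from $\B^5$ to $\sS^3$, it allows $\int|\nabla u|^4$ in place of the Hessian energy of \cite{HR}. The idea is as follows. If $u$ is almost constant on the boundary of an $n$ face, then $u$ has a homotopy class on that face, however much it oscillates inside. These classes add under subdivision, and their coboundary is $S_u$. The two identities can fail only next to an $n-1$ face on which $u$ oscillates. Because $n-1$ is below the critical dimension $sp$, the weighted numbers of such faces can be summed over all dyadic scales with no logarithmic loss. Condition $(\mathrm H_n)$ ensures that each of them contributes a bounded error.

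Several tools come from earlier work. Obstruction theory on generic skeleta is used in \cite{HL1}, and grids are used to describe singularities in \cite{CO}. The estimates for the extension by averages follow J. Bourgain, Brezis and Mironescu \cite{BBM}. Lemma \ref{retr} is a variant of the thickening and shrinking of \cite{BPV2}. In Section \ref{fail}, the logarithmic divergence of a branched transport cost is the mechanism of \cite{Be2}, and the use of a periodic map is taken from \cite{DV}. What we add there is the treatment of a general cohomological relation and of all $s>0$.

\section{Preliminaries}
From now on $n=sp\geq2$ is an integer and, unless otherwise stated, $m>n$. We write $\B=\B^m$, and $\B_R$ for the concentric ball of radius $R$. The letter $c$ denotes constants that depend only on $m,s,p$ and $N$. Put $q=p$ if $s<1$ and $q=2n$ if $s\geq1$, so that $q>n$. We will work with the energy
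$$
E(u,\Omega)\ =\ \int_\Omega\int_\Omega\frac{|u(x)-u(y)|^q}{|x-y|^{m+n}}\,dx\,dy\ ,
$$
which is the $q$th power of the $W^{n/q,q}$ seminorm and scales like a length to the power $m-n$. The Gagliardo--Nirenberg inequality $\|f\|_{W^{\theta s',p'/\theta}}\leq C\|f\|_{L^\infty}^{1-\theta}\|f\|^\theta_{W^{s',p'}}$ holds on $\B$ for $0<\theta<1$ and $(s',p')\neq(1,1)$, see \cite{BM2}. Hence
\begin{equation}\label{GN}
E(f,\B)\leq c\|f\|_{L^\infty}^{q-p}\|f\|^p_{W^{s,p}}\ ,\qquad
\|f\|^p_{W^{s,p}}\leq c\|f\|_{L^\infty}^{p-1}\|f\|_{W^{n,1}}\ .
\end{equation}

We give each covering of $N$ the lifted metric, and embed the finite ones isometrically in Euclidean spaces. The next estimate is due to Mironescu and Van Schaftingen \cite{MV}. We include the short proof for the maps that we need.

\begin{Lm}\label{lift}
Let $\hat N$ be a finite covering of $N$, and let $\Sigma$ be a finite, possibly empty, union of planes of codimension at least $3$. Any continuous $u:\B\setminus\Sigma\to N$ has a continuous lift $\hat u$ to $\hat N$, and $E(\hat u,\B)\leq cE(u,\B)$, where $c$ also depends on $\hat N$.
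\end{Lm}
{\it Proof.} The lift exists because $\B\setminus\Sigma$ is simply connected. Almost every line misses $\Sigma$. On the intersection of such a line with $\B$, the local triviality of the covering and Morrey's inequality give, for $a<b$,
$$
|\hat u(a)-\hat u(b)|^q\ \leq\ c\big(\mathop{\rm osc}_{[a,b]}u\big)^q\ \leq\ c(b-a)^{1/2}\int_a^b\!\int_a^b\frac{|u(t)-u(t')|^q}{|t-t'|^{5/2}}\,dt\,dt'\ .
$$
Multiply by $(b-a)^{-1-n}$ and integrate in $a,b$. The integral of $(b-a)^{-n-1/2}$ over the intervals containing $t$ and $t'$ is at most $c|t-t'|^{3/2-n}$. This proves the one dimensional inequality, which we integrate over all lines.
\cqfd

\noindent{\bf The Extension by Averages}
\smallskip

Fix $0\leq\varphi\in\mathcal C_c^\infty(\B)$ with integral $1$. For a measurable $u:\B_{R+3}\to N$, $x\in\B_R$ and $0<t\leq1$, let
$$
U(t,x)=\int u(x+tz)\varphi(z)\,dz\ ,\qquad
\lambda(t,x)=t^{-2m}\int_{\B_{3t}(x)}\int_{\B_{3t}(x)}|u(y)-u(z)|^q\,dy\,dz\ .
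$$
We use the same formula for $U$ wherever it makes sense; thus $U(0,\cdot)=u$. The first derivatives of $U$ in $t$ and $x$ are averages of $u$ against kernels of integral zero. So $|\nabla U|\leq c/t$ and, by Jensen's inequality,
\begin{equation}\label{ptw}
\dist(U(t,x),N)^q+\big(t|\nabla U(t',x')|\big)^q\ \leq\ c\lambda(t,x)\qquad\mbox{if }t\leq t'\leq2t,\ |x'-x|\leq t\ .
\end{equation}
Integrating first in $x$ and then over $t\geq|y-z|/6$, we find
\begin{equation}\label{lam}
\int_{\B_R}\int_0^1\lambda(t,x)\,t^{-n-1}\,dt\,dx\ \leq\ cE(u,\B_{R+3})\ .
\end{equation}
Fix $\rho_0>0$ so that the nearest point projection to $N$ is smooth on the $2\rho_0$ neighborhood of $N$. For a form $\omega$ on $N$, we denote by $\bar\omega$ a compactly supported smooth form on $\R^\ell$ that agrees, on the $\rho_0$ neighborhood, with the pull-back of $\omega$ by this projection.

\medskip
\noindent{\bf The Coefficient Group}
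\smallskip

Let $G=\Pi_n(\tilde N)\simeq\Pi_n(N)$, where $\tilde N$ is the universal covering. Its elements are free homotopy classes of maps $\sS^n\to\tilde N$, and the deck transformations act on it.

\begin{Lm}\label{group}
Assume $(\mathrm H_n)$. For some $k\geq0$ there is a closed $\R^k$ valued $n$ form $\omega$ on $\hat N$ whose period homomorphism $I:G\to\R^k$ has finite kernel and image $\Z^k$. Moreover, $G$ has a finite symmetric generating set that is invariant under all deck transformations of $\tilde N\to N$.
\end{Lm}
{\it Proof.} The map $G\to H_n(\hat N;\R)$ has finite kernel, and its image lies in the integral lattice. A $\Z$ basis of the image is linearly independent over $\R$, and de Rham's theorem gives closed forms dual to it. In particular $G$ is finitely generated. The subgroup $\Pi_1(\hat N)$ of the deck group has finite index and preserves $I$, whose fibers are finite. So every orbit in $G$ is finite, and we may add to a finite symmetric generating set all its images.
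\cqfd

{\it We assume $(\mathrm H_n)$ until the end of Section \ref{dens}.} We write $|g|$ for the word length with respect to this generating set. Each set $\{g:|I(g)|\leq A\}$ is finite, so $|g|$ is bounded on it. If $G$ is finite, then $k=0$ and the form $\omega$ may be ignored.

\section{A Strongly Dense Family with Planar Singularities}
\subsection{The Family $\mathcal R$ and Its Connections}
Let $\mathcal R$ consist of the maps $u\in\mathcal C^\infty(\overline\B\setminus\Sigma,N)$ for which $\Sigma$ is a finite union of planes, each defined by fixing $n+1$ of the coordinates, and
$$
|\nabla^ju(x)|\ \leq\ C_j\dist(x,\Sigma)^{-j}\qquad\mbox{for all }j\geq1\ .
$$
Here $\Sigma$ and $C_j$ depend on $u$. Such maps belong to $W^{n,1}$. We use the strong density theorem of \cite{Be1}, \cite{BPV2}, \cite{BM1}, \cite{D1} in the following form. It is stated in \S1 of \cite{D2} for the class called $\mathcal R^{\rm rig}$ there, whose singular sets are dual skeleta of cubical grids.

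\begin{Lm}\label{strong}
$\mathcal R$ is strongly dense in $W^{s,p}(\B,N)$.
\end{Lm}

For each $u\in\mathcal R$ we fix a lift $\tilde u:\overline\B\setminus\Sigma\to\tilde N$, which exists since $n+1\geq3$.

A {\it grid} of side $\eps$ is the decomposition of $\R^m$ into closed cubes with vertices in a translate of $\eps\Z^m$. Faces are oriented by the order of the coordinates. Let $K$ be a finite contractible subcomplex, with skeleta $K^i$, and let $C^i(K)$ be the group of $G$ valued cellular $i$ cochains. Put
$$
\|a\|=\sum_\sigma|a(\sigma)|\quad\mbox{for }a\in C^i(K)\ ,\qquad
\M(a)=\eps^{m-n}\|a\|\quad\mbox{for }a\in C^n(K)\ .
$$
If $\tilde u$ is continuous on $K^n$, we define $S_u\in C^{n+1}(K)$ by letting $S_u(\tau)$ be the class of $\tilde u|\p\tau$. Since $K^n$ is $n-1$ connected, $S_u(\tau)$ is the image of the cycle $\p\tau$ under the homomorphism $H_n(K^n)\simeq\Pi_n(K^n)\to G$. Therefore $S_u$ is a cocycle and is additive under subdivision. A {\it connection} for $u$ on $K$ is an $a\in C^n(K)$ with $\delta a=S_u$.

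For $0<\kappa<1$, a grid is {\it $\kappa$ admissible} for $u$ if its $n$ skeleton is at distance at least $\kappa\eps$ from $\Sigma$. For $\frac12<R<1$, let $K(R)$ be the complex formed by the cubes that meet $\overline{\B_R}$. It is star-shaped, because moving a point towards $0$ does not increase the distance from $0$ of the nearest cube containing that point. The letter $C$ will denote constants that may depend on $u,\kappa,R$, but not on the grid or on $\eps$.

\subsection{A Smooth Projection to the $n$ Skeleton}
For the grid with vertices $\Z^m$, let $T$ be the set of points having at least $n+1$ coordinates in $\Z+\frac12$. For other grids, define $T$ by translation and scaling.

\begin{Lm}\label{retr}
For a grid of side $\eps$, there is a smooth map $\Phi$ from $\R^m\setminus T$ to the $n$ skeleton with
$$
|\nabla^j\Phi(x)|\ \leq\ c\,\eps\dist(x,T)^{-j}\qquad\mbox{for }1\leq j\leq n\ .
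$$
It sends each face into itself, commutes with the translations of the grid, and is constant on the cube of side $\eps/2$ centered at each vertex. For small $\theta>0$, there is also a smooth $\Phi_\theta:\R^m\to\R^m$ that sends each cube into itself, equals $\Phi$ where $\dist(x,T)\geq\theta$, and satisfies $|\nabla^j\Phi_\theta|\leq c\,\eps\theta^{-j}$ for $1\leq j\leq n$.
\end{Lm}
{\it Proof.} We may take the vertices to be $\Z^m$. The distance $D(x)$ from $x$ to $T$ in the maximum norm is the $(n+1)$th smallest of the numbers $\dist(x_i,\Z+\frac12)$. For a small constant $c_0$, the periodic function
$$
r(x)\ =\ c_0\Big[\sum_{J\subset\{1,\dots,m\},\ \#J=n+1}\Big(\sum_{i\in J}\cos^2\pi x_i\Big)^{-1}\Big]^{-1/2}
$$
satisfies $D/c\leq r\leq D/2\leq\frac14$ and $|\nabla^jr|\leq cD^{1-j}$ off $T$. Choose a smooth $\chi:\R\to[0,1]$ that is $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$, and put
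$$
\Phi_i(x)\ =\ k+\chi\Big(\frac{x_i-k-\frac12}{r(x)}\Big)\qquad\mbox{for }x_i\in[k,k+1],\ k\in\Z\ .
$$
Then $\Phi_i=k$ for $|x_i-k|\leq\frac14$, so $\Phi$ is smooth off $T$. The number $\Phi_i(x)$ is an integer unless $\dist(x_i,\Z+\frac12)<r(x)$, and this happens for at most $n$ indices. The derivative bounds follow from the chain rule. To get $\Phi_\theta$, replace $r$ by $\theta'\psi(r/\theta')$. Here $\theta'$ is a small fixed multiple of $\theta$, and $\psi$ is smooth and nondecreasing, equal to $\frac12$ near $0$ and to the identity on $[1,\infty)$.
\cqfd

\subsection{Insertion of Bubbles into an $n$ Face}
\begin{Lm}\label{bubble}
Let $u$ be smooth near an $n$ face $\sigma$ of side $\eps$, with a given lift $\tilde u$. Suppose that $A\geq1$ and $\eps^j|\nabla^ju|\leq A^j$ on $\sigma$ for $1\leq j\leq n$. For every $g\in G$ there is a smooth $N$ valued map $w$ near $\sigma$, with a lift $\tilde w$ equal to $\tilde u$ near $\p\sigma$, such that the difference class of $\tilde w|\sigma$ and $\tilde u|\sigma$ is $g$ and
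$$
\eps^j|\nabla^jw|\ \leq\ c\,(A^n+|g|)^{j/n}\qquad\mbox{on }\sigma,\quad1\leq j\leq n\ .
$$
\end{Lm}
{\it Proof.} We may assume that $g\neq0$ and $\sigma=[-\frac12,\frac12]^n\times\{0\}$. Write $x'=(x_1,\dots,x_n)$. First replace $\tilde u(x)$ by $\tilde u(\mu(x')x)$, where $0\leq\mu\leq1$ is smooth, vanishes on $[-\frac18,\frac18]^n$, and is $1$ outside $[-\frac14,\frac14]^n$. This does not change the homotopy class on $\sigma$ relative to $\p\sigma$. The new map has the constant value $y=\tilde u(0)$ for $x'\in[-\frac18,\frac18]^n$.

Fix $y_0\in\tilde N$ and, for each generator of $G$, a smooth representative $[0,1]^n\to\tilde N$ equal to $y_0$ near the boundary. After a deck transformation, which does not change $|g|$, we may assume that $y$ is within the intrinsic diameter of $N$ from $y_0$. Write $g$ as a sum of $|g|$ generators. Place their representatives in disjoint subcubes of $[-\frac1{16},\frac1{16}]^n$ of side $|g|^{-1/n}/c$, with the value $y_0$ between them. On the rest of $[-\frac18,\frac18]^n$, pass smoothly from $y_0$ to $y$ along a shortest geodesic. Use this function of $x'$ in place of the constant $y$, and project to $N$.
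\cqfd

\subsection{Singularity Cancellation}
\begin{Th}[Singularity Cancellation]\label{SC}
Let $u\in\mathcal R$, $0<\kappa<1$ and $\frac12<R<1$. Suppose that $\eps$ is sufficiently small and that $a$ is a connection for $u$ on the complex $K=K(R)$ of a $\kappa$ admissible grid of side $\eps$. Then there is a $u'\in\mathcal C^\infty(\overline{\B_R},N)$ with
$$
\|u'-u\|_{W^{n,1}(\B_R)}\ +\ \eps^{-n}\HF^m\{x\in\B_R:u'(x)\neq u(x)\}\ \leq\ c\,\M(a)+C\eps\ .
$$
\end{Th}
{\it Proof.} Take $\eps$ so small that the $2\sqrt m\,\eps$ neighborhood of $K$ lies in $\B$. Fix $L\geq2\sqrt m$, depending only on $u$, so that $\eps^j|\nabla^ju|\leq1$ for $1\leq j\leq n$ wherever $\dist(x,\Sigma)\geq L\eps/2$. Call a cube or face of $K$ {\it close} if its distance from $\Sigma$ is less than $L\eps$. There are at most $C\eps^{n+1-m}$ of these. On an $n$ face $\sigma$, the hypothesis of Lemma \ref{bubble} holds with $A_\sigma=1$ if $\sigma$ is not close. By admissibility, it holds with $A_\sigma=C$ if $\sigma$ is close.

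Insert the class $-a(\sigma)$ in each face with $a(\sigma)\neq0$. We get a smooth map $w$ on a thin neighborhood of $K^n$, with $S_w=S_u-\delta a=0$. So $w|K^n$ extends continuously to $K^{n+1}$. Since $K$ is contractible, the inclusion $K^n\to K^{n+1}$ is null-homotopic by cellular approximation. Hence $w|K^n$ is null-homotopic.

Let $Y$ be the union of the close cubes and of the cubes that contain a face with $a(\sigma)\neq0$. Let $D_Y$ be the distance to $Y$ in the maximum norm. Choose a smooth $\zeta:\R^m\to[0,1]$ with $\zeta=1$ where $D_Y\leq3\eps$, $\zeta=0$ where $D_Y\geq4\eps$, and $|\nabla^j\zeta|\leq c\eps^{-j}$. Near the compact polyhedron
$$
Z\ =\ \{(x,y)\in\R^m\times K^n\ :\ |x-y|_\infty\leq\eps\}\ ,
$$
define
$$
W(x,y)\ =\ \begin{cases}w(y)&\mbox{if }D_Y(x)<3\eps\ ,\\ u\big(x+\zeta(x)(y-x)\big)&\mbox{if }D_Y(x)>2\eps\ .\end{cases}
$$
If $(x,y)\in Z$ and $D_Y(x)>2\eps$, then $D_Y(y)>\eps$. So $w=u$ near $y$, and the segment $[x,y]$ is at distance at least $L\eps/2$ from $\Sigma$. Thus the two formulas are compatible, and $W$ is smooth near $Z$.

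The set $Z$ deformation retracts to $\{(y,y):y\in K^n\}$, where $W(y,y)=w(y)$. So $W$ is null-homotopic on a small regular neighborhood of $Z$. By the homotopy extension property and smoothing, we can extend it, with no change near $Z$, to a smooth map $W:\R^{2m}\to N$. No estimate on this extension will be needed.

For $x\in K\setminus T$ we have $(x,\Phi(x))\in Z$, and we set $u_0(x)=W(x,\Phi(x))$. Then $u_0=u$ where $\zeta=0$. Let $\mathcal Q$ be the family of cubes of $K$ on which $\zeta$ is not identically zero. With $\mu_Q=\sum_{\sigma\subset Q}(A_\sigma^n+|a(\sigma)|)\geq1$, we have
$$
\#\mathcal Q\ \leq\ \sum_{Q\in\mathcal Q}\mu_Q\ \leq\ c\|a\|+C\eps^{n+1-m}\ .
$$
The map $x+\zeta(x)(\Phi(x)-x)$ obeys the same derivative bounds as $\Phi$. So Lemmas \ref{retr} and \ref{bubble} give
$$
|\nabla^ju_0|\ \leq\ c\,\mu_Q^{j/n}\dist(x,T)^{-j}\qquad\mbox{on }Q,\quad1\leq j\leq n\ .
$$
Since $T$ has codimension $n+1$, it follows that $\int_Q|\nabla^ju_0|\leq c\mu_Q\eps^{m-n}$. Also $\int_Q|\nabla^ju|\leq\eps^{m-n}$ if $Q$ is not close, and the integral of $|\nabla^ju|$ over all the close cubes is at most $C\eps$. Summing over $\mathcal Q$ gives the asserted estimate for $u_0$.

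Finally, $u_\theta(x)=W(x,\Phi_\theta(x))$ is smooth. It differs from $u_0$ on a subset of $K$ of measure $O(\theta^{n+1})$, where its derivatives of order at most $n$ are $O(\theta^{-n})$. The implied constants do not depend on $\theta$. So $u_\theta\to u_0$ in $W^{n,1}(\B_R)$, and we take $u'=u_\theta$ with $\theta$ small enough.
\cqfd

\section{Connecting Singularities with Controlled Mass}\label{mass}
Fix $u\in\mathcal R$. We look for connections whose mass is at most $cE(u,\B)$, up to an error that tends to zero with the side of the grid.

Lifting $u$ to $\hat N$ changes neither $S_u$ nor $|\nabla u|$, and by Lemma \ref{lift} it multiplies the energy by at most $c$. So in this section we may assume that the form $\omega$ of Lemma \ref{group} is defined on $N$ itself. We keep the same word length on $G$.

Extend $u$ and $\tilde u$ outside $\B$ by composing with $x\mapsto x/|x|^2$. The extensions are locally Lipschitz off a closed set $\Sigma'$ with $\HF^{m-n}(\Sigma')=0$. On $\B_{6m}$ the folding map is Lipschitz and at most two to one, and its Jacobian is bounded away from zero. Thus
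\begin{equation}\label{fold}
E(u,\B_{6m})\ \leq\ cE(u,\B)\ .
\end{equation}
Let $U$ be the extension of $u$ by averages.

\subsection{Estimates for Choosing the Grids}
For $h\in[0,1]^m$ and $j\geq0$, let $K_j=K_j(h)$ be the subdivision of $h+[-2,2]^m$ into cubes of side $\eps_j=2^{-j}$. For almost every $h$, all the skeleta $K_j^n$ miss $\Sigma'$. We consider only such $h$. Then $U$ is Lipschitz on $[0,1]\times K_j^n$.

Call an $n-1$ face $F$ of $K_j$ {\it good} if
$$
\mathop{\rm diam}U\big([0,\eps_j]\times F\big)\ \leq\ \rho\ ,
$$
and {\it bad} otherwise. The constant $\rho>0$ depends only on $m$ and $N$ and will be fixed in \S\ref{classes}. Let $\nu_j(h)$ be the number of bad faces of $K_j$.

\begin{Lm}\label{count}
$\displaystyle\int_{[0,1]^m}\sum_{j=0}^\infty\eps_j^{m-n}\nu_j(h)\,dh\ \leq\ cE(u,\B)$.
\end{Lm}
{\it Proof.} Let $F$ be an $n-1$ face of side $\eps=\eps_j$, and put $\mu_F(t)=t^{1-n}\int_F\lambda(t,x)\,d\HF^{n-1}$. If $0<t\leq\eps$, a ball of radius $t$ centered on $F$ meets $F$ in measure at least $t^{n-1}/c$. So (\ref{ptw}) gives
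$$
t\sup_F|\nabla U(t',\cdot)|\ \leq\ c\,\mu_F(t)^{1/q}\qquad\mbox{for }t\leq t'\leq2t\ .
$$
Join any two points of $[0,\eps]\times F$ by two segments in the $t$ direction and one segment in $\{\eps\}\times F$. For the first two use $t'=t$. For the third use $t'=\eps$ and average over $\eps/2\leq t\leq\eps$. With H\"older's inequality, this yields
$$
\mathop{\rm diam}U\big([0,\eps]\times F\big)\ \leq\ c\int_0^\eps\mu_F(t)^{1/q}\,\frac{dt}t\ \leq\ c\Big(\int_0^\eps\Big(\frac\eps t\Big)^{1/2}\mu_F(t)\,\frac{dt}t\Big)^{1/q}.
$$
Hence
$$
\nu_j(h)\ \leq\ c\int_0^{\eps_j}\Big(\frac{\eps_j}t\Big)^{1/2}t^{-n}\int_{K_j^{n-1}}\lambda(t,x)\,d\HF^{n-1}\,dt\ .
$$
The skeleton $K_j^{n-1}$ lies in at most $c\eps_j^{n-1-m}$ planes. By Fubini's theorem, the average in $h$ of the inner integral is at most $c\eps_j^{n-1-m}\int_{[-2,3]^m}\lambda(t,x)\,dx$. Therefore
$$
\eps_j^{m-n}\int_{[0,1]^m}\nu_j(h)\,dh\ \leq\ c\int_0^{\eps_j}\Big(\frac t{\eps_j}\Big)^{1/2}t^{-n-1}\int_{[-2,3]^m}\lambda(t,x)\,dx\,dt\ .
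$$
Since $\sum_{\eps_j\geq t}(t/\eps_j)^{1/2}\leq c$, the lemma follows from (\ref{lam}) and (\ref{fold}).
\cqfd

\subsection{A Homotopy Class for Each $n$ Face}\label{classes}
Fix $h$. Let $S_j$ be the cocycle $S_u$ on $K_j$. Let $\sd$ be the subdivision of chains, and $\sd^*:C^i(K_{j+1})\to C^i(K_j)$ its transpose. Thus $\sd^*S_{j+1}=S_j$.

Choose $0<\rho_1<\rho_0$ so that $3\rho_1$ is less than the injectivity radius of $N$. A {\it small ball} will mean a closed geodesic ball of radius $\rho_1$ in $\tilde N$. If $\sigma$ is an $n$ face and $\tilde u(\p\sigma)$ lies in a small ball, we close up $\tilde u|\sigma$ with a disk in that ball and obtain a class $\langle\sigma\rangle\in G$. The choices do not matter, since two intersecting small balls lie in one contractible ball.

Now fix $\rho<\rho_0/(2m)$ so small that the following holds. If $X$ is a connected union of good faces of $K_j$ or $K_{j+1}$, contained in one cube of $K_j$, then $\tilde u(X)$ lies in the small ball centered at any of its points. This is possible because $X$ consists of a bounded number of faces, and a connected set lying over a ball of radius $\rho_1$ in $N$ stays in one sheet.

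Call an $n$ face {\it regular} if all its $n-1$ faces are good. Since $n\geq2$, its boundary is connected, so its class $\langle\sigma\rangle$ is defined. To deal with the other faces, we introduce, for every $n$ face,
$$
\beta(\sigma)\ =\ \int_\sigma u^\#\omega\ +\ \int_{[0,1]\times\p\sigma}U^\#\bar\omega\ \in\ \R^k\ .
$$
This expression is linear in the chain $\sigma$, and the second term vanishes on cycles. So
\begin{equation}\label{beta}
\beta(\sd\sigma)=\beta(\sigma)\ ,\qquad\beta(\p\tau)=I(S_j(\tau))\quad\mbox{for each $n+1$ face $\tau$ of }K_j\ .
\end{equation}
For $\sigma$ in $K_j$, the bound $|\nabla U|\leq c/t$ gives
\begin{equation}\label{top}
\Big|\int_{[\eps_j,1]\times\p\sigma}U^\#\bar\omega\Big|\ \leq\ c\,\eps_j^{n-1}\int_{\eps_j}^1t^{-n}\,dt\ \leq\ c\ .
\end{equation}

Suppose that $\sigma$ is regular and $x_0\in\p\sigma$. The Euclidean ball of radius $\rho_0$ about $u(x_0)$ contains $U([0,\eps_j]\times\p\sigma)$ and the projection of the small ball about $\tilde u(x_0)$. On it, $\bar\omega=d\alpha$ with $|\alpha|\leq c$. By Stokes' theorem,
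$$
I(\langle\sigma\rangle)=\int_\sigma u^\#\omega-\int_{\p\sigma}u^\#\alpha\ ,\qquad
\int_{[0,\eps_j]\times\p\sigma}U^\#\bar\omega=\int_{\{\eps_j\}\times\p\sigma}U^\#\alpha-\int_{\p\sigma}u^\#\alpha\ .
$$
The integral over $\{\eps_j\}\times\p\sigma$ is bounded by $c$. With (\ref{top}) we get $|I(\langle\sigma\rangle)-\beta(\sigma)|\leq c$.

Define $b_j\in C^n(K_j)$ by $b_j(\sigma)=\langle\sigma\rangle$ if $\sigma$ is regular. Otherwise, choose $b_j(\sigma)$ so that $I(b_j(\sigma))$ is a point of $\Z^k$ nearest to $\beta(\sigma)$. In both cases,
\begin{equation}\label{round}
|I(b_j(\sigma))-\beta(\sigma)|\ \leq\ c\ .
\end{equation}

\begin{Lm}\label{errors}
The cochains $e_j=S_j-\delta b_j$ and $f_j=b_j-\sd^*b_{j+1}$ satisfy
$$
\delta e_j=0\ ,\qquad\sd^*e_{j+1}=e_j+\delta f_j\ ,\qquad\|e_j\|\leq c\,\nu_j\ ,\qquad\|f_j\|\leq c\,(\nu_j+\nu_{j+1})\ .
$$
\end{Lm}
{\it Proof.} The identities follow from $\delta S_j=0$ and $\sd^*S_{j+1}=S_j$. By (\ref{beta}) and (\ref{round}), all values of $I\circ e_j$ and $I\circ f_j$ are bounded by $c$. So all values of $e_j$ and $f_j$ have word length at most $c$. It remains to count the nonzero ones.

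Suppose that all the $n-1$ faces of an $n+1$ face $\tau$ are good. Their union $X$ is connected, so $\tilde u(X)$ lies in a small ball $O$. Compose $\tilde u$ with the homotopy equivalence $\tilde N\to\tilde N/O$. On $\p\tau$, the resulting map factors through $\p\tau/X$, which is a wedge of spheres, one for each $n$ face. Hence $S_j(\tau)$ is the signed sum of the classes of these faces, that is, $e_j(\tau)=0$.

Likewise, suppose that an $n$ face $\sigma$ of $K_j$ and its $2^n$ subfaces $\sigma'$ in $K_{j+1}$ are all regular. The $n-1$ skeleton of the subdivided face is connected and is mapped into one small ball. The same collapse gives $\langle\sigma\rangle=\sum\langle\sigma'\rangle$, that is, $f_j(\sigma)=0$.

So every nonzero value occurs on a face containing a bad face, and each bad face lies in at most $c$ faces of $K_j$.
\cqfd

\subsection{Passing from One Grid to the Next}
We will transfer cochains through arbitrarily many scales. It is therefore essential that the first inequality below has constant $1$.

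\begin{Lm}\label{refine}
There are homomorphisms $P:C^i(K_j)\to C^i(K_{j+1})$ and $H:C^i(K_{j+1})\to C^{i-1}(K_{j+1})$ with $\delta P=P\delta$, $\ 1-P\sd^*=\delta H+H\delta$, and
$$
\M(Pa)\leq\M(a)\quad\mbox{for }a\in C^n(K_j)\ ,\qquad\|He\|\leq c\|e\|\quad\mbox{for }e\in C^{n+1}(K_{j+1})\ .
$$
\end{Lm}
{\it Proof.} Consider first integer chains in dimension one. For each coarse edge $[x_0,x_2]$ with midpoint $x_1$, put
$$
\pi x_1=x_0\ ,\qquad\pi[x_0,x_1]=0\ ,\qquad\pi[x_1,x_2]=[x_0,x_2]\ ,\qquad Dx_1=[x_0,x_1]\ .
$$
Let $\pi$ fix the coarse vertices, and let $D$ vanish on these and on all edges. Then $\pi$ is a chain map and $1-\sd\pi=\p D+D\p$. In dimension $m$ the same holds, with the usual signs, for
$$
\pi^{\otimes m}\qquad\mbox{and}\qquad\sum_{i=1}^m(\sd\pi)^{\otimes(i-1)}\otimes D\otimes1^{\otimes(m-i)}\ .
$$
Let $P$ and $H$ be their transposes. The matrix of $H$ has bounded entries, and a bounded number of nonzero ones in each row and column. The map $\pi^{\otimes m}$ sends each fine $n$ face to a coarse $n$ face or to $0$. A coarse $n$ face has at most $2^{m-n}$ preimages, because an edge has one and a vertex has at most two. Thus $\|Pa\|\leq2^{m-n}\|a\|$, which is the mass inequality.
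\cqfd

\subsection{Estimating the Mass of the Connection}
Up to translation, $K_0$ is a fixed contractible complex. A chain contraction therefore gives an $a_0\in C^n(K_0)$ with $\delta a_0=e_0$ and $\|a_0\|\leq c\|e_0\|$. Define inductively
$$
a_{j+1}\ =\ P(a_j+f_j)+He_{j+1}\ .
$$
If $\delta a_j=e_j$, then Lemmas \ref{errors} and \ref{refine} show that
$$
\delta a_{j+1}=P\sd^*e_{j+1}+\delta He_{j+1}=e_{j+1}\ ,\qquad
\M(a_{j+1})\leq\M(a_j)+c\,\eps_j^{m-n}(\nu_j+\nu_{j+1})\ .
$$
So for every $J$,
\begin{equation}\label{tele}
\delta(a_J+b_J)=S_J\ ,\qquad\M(a_J)\ \leq\ c\sum_{j=0}^\infty\eps_j^{m-n}\nu_j(h)\ .
\end{equation}

\begin{Th}[Mass Bound]\label{MB}
For every $u\in\mathcal R$ there is a $\kappa>0$ with the following property. If $\frac12<R<1$ and $\eps=2^{-J}$ is sufficiently small, then there are a $\kappa$ admissible grid of side $\eps$ and a connection $a$ for $u$ on $K(R)$ with
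$$
\M(a)\ \leq\ cE(u,\B)+C\eps\ .
$$
\end{Th}
{\it Proof.} Each plane of $\Sigma$ is given by $n+1$ equations $x_i=t_i$. Each $n$ face has $m-n$ constant coordinates, so one of them occurs among these equations. The grid with vertices $h+\eps\Z^m$ is therefore $\kappa$ admissible if $\dist(t_i,h_i+\eps\Z)\geq\kappa\eps$ for all the equations of all the planes. Each equation excludes a set of $h\in[0,1]^m$ of measure at most $2\kappa$. Fix $\kappa$ so that the total excluded measure is at most $\frac12$. By Lemma \ref{count}, we can choose one of the remaining $h$ so that (\ref{tele}) gives $\M(a_J)\leq cE(u,\B)$.

Let $a$ be the restriction of $a_J+b_J$ to $K(R)$. It remains to estimate $b_J$ there. For small $\eps$, the $\eps$ neighborhood of $K(R)$ lies in $\B$. Let $\sigma$ be an $n$ face of $K(R)$.

If $\dist(\sigma,\Sigma)\geq L\eps$ with $L\geq2$, then $|\nabla U|\leq C/(L\eps)$ on $[0,\eps]\times\sigma$. For a large $L$ depending only on $u$, the face $\sigma$ is then regular and all of $\tilde u(\sigma)$ lies in a small ball. So $b_J(\sigma)=0$.

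There are at most $C\eps^{n+1-m}$ other faces. For each of them, $|\nabla U|\leq C/\eps$ on $[0,\eps]\times\sigma$. This follows from admissibility when $t\leq\kappa\eps/2$, and from $|\nabla U|\leq c/t$ otherwise. By (\ref{top}) we get $|\beta(\sigma)|\leq C$, and then $|b_J(\sigma)|\leq C$ by (\ref{round}). These faces contribute at most $C\eps$ to the mass.
\cqfd

\section{Sequential Weak Density in $W^{s,p}(\B^m,N)$}\label{dens}
\begin{Th}\label{WD}
If $n=sp\geq2$ is an integer and $N$ satisfies $(\mathrm H_n)$, then weak density holds in $W^{s,p}(\B^m,N)$ for every $m$. More precisely, each $v$ in this space is the a.e. limit of maps $v_i\in\mathcal C^\infty(\overline{\B^m},N)$ with
$$
\limsup_{i\to\infty}\|v_i-v\|^p_{W^{s,p}}\ \leq\ c\,\|v\|^p_{W^{s,p}}\ .
$$
\end{Th}
{\it Proof.} For $m\leq n$ smooth maps are strongly dense, so let $m>n$. By Lemma \ref{strong}, choose $u_i\in\mathcal R$ converging strongly to $v$. By (\ref{GN}), $E(u_i,\B)\to E(v,\B)$. By the continuity of dilations, there are $R_i\in(\frac12,1)$ such that $u_i(R_i\,\cdot)$ also converges strongly to $v$.

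Apply Theorems \ref{MB} and \ref{SC} to $u_i$ and $R_i$, with $\eps$ small depending on $i$. We get $u_i'\in\mathcal C^\infty(\overline{\B_{R_i}},N)$ with
$$
\|u_i'-u_i\|_{W^{n,1}(\B_{R_i})}\leq cE(u_i,\B)+\frac1i\ ,\qquad\HF^m\{u_i'\neq u_i\}\leq\frac1i\ .
$$
The maps $v_i=u_i'(R_i\,\cdot)$ converge to $v$ in measure, and a subsequence converges a.e. Since $N$ is bounded, (\ref{GN}) applied to $v_i-u_i(R_i\,\cdot)$ and to $v$ gives
$$
\limsup_{i\to\infty}\|v_i-v\|^p_{W^{s,p}}\ \leq\ cE(v,\B)\ \leq\ c\,\|v\|^p_{W^{s,p}}\ .
$$
\cqfd

\section{Cohomological Relations and the Failure of Weak Density}\label{fail}
Let $X$ be the $n$ skeleton of the torus $\T^{n+1}=\R^{n+1}/\Z^{n+1}$, with its standard cell structure. In degrees at most $n$, each real cohomology class of $X$ is represented by a unique form on $\T^{n+1}$ with constant coefficients. In \S\ref{pull} and \S\ref{periodic} we assume:
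\begin{itemize}
\item[$(\mathrm F_n)$] {\it There are finitely many closed forms $\omega_i,\omega_i'$ on $N$, of degrees $j_i,j_i'\geq2$ with $j_i+j_i'=n+1$, an $n$ form $\eta$ on $N$, and a continuous $g_0:X\to N$ such that
$$
\sum_i\omega_i\wedge\omega_i'=d\eta\qquad\mbox{and}\qquad\sum_i\gamma_i\wedge\gamma_i'\neq0\ ,
$$
where $\gamma_i,\gamma_i'$ are the constant forms representing the pull-backs of $[\omega_i],[\omega_i']$ by $g_0$.}
\end{itemize}
We normalize so that $\sum\gamma_i\wedge\gamma_i'=dx_1\wedge\dots\wedge dx_{n+1}$. Note that $j_i,j_i'\leq n-1$. The constants $c$ may now depend on these data.

\subsection{A Pull-back Controlled by the Energy}\label{pull}
For $s<1$ the energy does not control $u^\#\omega$, so we use a substitute. Let $u:\B_{R+3}\to N$ have finite energy. Let $\chi(t,x)$ be the characteristic function of $\{\dist(U,N)\geq\rho_0\}$, and put $\Lambda(x)=1+\int_0^1\chi(t,x)\,t^{-n-1}dt$. By (\ref{ptw}) and (\ref{lam}),
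\begin{equation}\label{Lam}
\int_{\B_R}\Lambda\,dx\ \leq\ c\big(R^m+E(u,\B_{R+3})\big)\ .
\end{equation}
Write $\iota$ for contraction with $\p/\p t$. For a closed $j$ form $\omega$ on $N$, with $2\leq j\leq n-1$, define forms on $\B_R$ by
$$
U^\#\bar\omega=\phi_t+dt\wedge\psi_t\ ,\qquad A_t=\int_0^t\iota\,U^\#d\bar\omega\ dt'\ ,\qquad\xi_t=\phi_t-A_t\ .
$$
We have $|\phi_t|+|\psi_t|\leq ct^{-j}$ and $|\iota\,U^\#d\bar\omega|\leq c\chi t^{-j-1}$. Over any open set where $u$ is smooth, the identity $\iota\,U^\#d\bar\omega=\p_t\phi_t-d\psi_t$ gives
\begin{equation}\label{cohom}
\xi_t\ =\ u^\#\omega+d\int_0^t\psi_{t'}\,dt'\ .
\end{equation}
We denote the form $\xi_t$ at $t=1$ by $u^\natural\omega$.

\begin{Lm}\label{forms}
\begin{itemize}
\item[(a)] $|u^\natural\omega|\leq c\Lambda^{j/n}$.
\item[(b)] If $u_l\to u$ a.e. and $E(u_l,\B_{R+3})$ is bounded, then $u_l^\natural\omega\to u^\natural\omega$ weakly in $L^{n/j}(\B_R)$.
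\item[(c)] If $u$ is smooth, then $u^\natural\omega$ is smooth and closed, and $\sum_iu^\natural\omega_i\wedge u^\natural\omega_i'=d\,\Xi$ for a smooth $n$ form $\Xi$ with $|\Xi|\leq c\Lambda$.
\end{itemize}
\end{Lm}
{\it Proof.} For $0<\theta\leq1$ we have $|A_\theta|\leq c\theta^{n-j}\Lambda$ and $|A_1-A_\theta|\leq c\theta^{-j}$. The choice $\theta=\Lambda^{-1/n}$ proves (a).

In (b), the forms $\phi_1$ and $A_1-A_\theta$ converge uniformly for each fixed $\theta$. By (\ref{Lam}), $A_\theta$ tends to $0$ in $L^1$ as $\theta\to0$, uniformly in $l$. So there is convergence in $L^1$, while (a) gives a bound in $L^{n/j}$.

The first assertion of (c) follows from (\ref{cohom}). For the second, we omit the index $i$ and put primes on the forms associated with $\omega_i'$. By (\ref{cohom}),
$$
\p_t\sum\xi_t\wedge\xi_t'\ =\ d\sum\big(\psi_t\wedge\xi_t'+(-1)^j\xi_t\wedge\psi_t'\big)\ .
$$
The form $\vartheta=\sum\bar\omega\wedge\bar\omega'-d\bar\eta$ vanishes on the $\rho_0$ neighborhood of $N$, and
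$$
\sum\big(\psi_t\wedge\phi_t'+(-1)^j\phi_t\wedge\psi_t'\big)\ =\ \iota\,U^\#(d\bar\eta+\vartheta)\ .
$$
Also $d(\iota\,U^\#d\bar\eta)=\p_t\,d\big(U(t,\cdot)^\#\bar\eta\big)$, and $\sum\xi_0\wedge\xi_0'=d(u^\#\eta)$. Integration in $t$ gives the required identity with
$$
\Xi\ =\ U(1,\cdot)^\#\bar\eta+\int_0^1\Big[\iota\,U^\#\vartheta-\sum\big(\psi_t\wedge A_t'+(-1)^jA_t\wedge\psi_t'\big)\Big]dt\ .
$$
The first term is bounded, and $|\iota\,U^\#\vartheta|\leq c\chi t^{-n-1}$. Since $j\geq2$ and $j+j'=n+1$, Fubini's theorem gives
$$
\int_0^1|\psi_t||A_t'|\,dt\ \leq\ c\int_0^1\chi(\tau,x)\,\tau^{-j'-1}\int_\tau^1t^{-j}\,dt\,d\tau\ \leq\ c\Lambda\ .
$$
The terms $A_t\wedge\psi_t'$ are estimated in the same way.
\cqfd

\subsection{A Lower Bound for a Periodic Map}\label{periodic}
We first give a discrete version of the branched transport estimate that underlies \cite{Be2}.

\begin{Lm}\label{branch}
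Let $L\geq2$ be an integer, and divide $[0,L]^{n+1}$ into unit cubes. If $b$ is a real $n$ cochain with $\delta b=1$ on every cube, then
$$
L^{n+1}\log L\ \leq\ c\sum_\sigma|b(\sigma)|^{n/(n+1)}\ .
$$
\end{Lm}
{\it Proof.} Let $1\leq r\leq L/2$ be a power of $2$. There are at least $(L/2)^{n+1}$ cubes $Q$ of side $r$ with integer vertices. For each one, $\sum_{\sigma\subset\p Q}|b(\sigma)|\geq r^{n+1}$, and so $\sum_{\sigma\subset\p Q}\min\{r^{-n-1}|b(\sigma)|,1\}\geq1$. A face lies in the boundary of at most $2r^n$ such cubes. Therefore
$$
(L/2)^{n+1}\ \leq\ 2\sum_\sigma\min\{|b(\sigma)|/r,\ r^n\}\ .
$$
Now sum over $r$. For $t\geq0$, the sum of $\min\{t/r,r^n\}$ over all powers of $2$ is at most $ct^{n/(n+1)}$.
\cqfd

After a homotopy, we may assume that $g_0$ is smooth on a neighborhood of $X$. With $\Phi$ the map of Lemma \ref{retr} for the unit grid of $\R^{n+1}$, put
$$
g(x)\ =\ g_0\big(\Phi(x_1,\dots,x_{n+1})\big)\ ,\qquad x\in\R^m\ .
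$$
The map $g$ is $\Z^m$ periodic, is smooth off planes of codimension $n+1$, and has a constant value $y_0$ on $[-\frac14,\frac14]^m$. It belongs to $W^{n,1}_{loc}$, so it has locally finite energy by (\ref{GN}). The punctured torus deformation retracts to $X$, and $\Phi|X$ is homotopic to the identity. Hence $g^\#\omega_i-\gamma_i$ and $g^\#\omega_i'-\gamma_i'$ are exact on the complement of the singular set in $\T^m$.

\begin{Lm}\label{log}
If $L\geq2$ is an integer and smooth maps $v_l:\B_{3mL}\to N$ converge a.e. to $g$, then
$$
L^m\log L\ \leq\ c\Big(L^m+\liminf_{l\to\infty}E(v_l,\B_{3mL})\Big)\ .
$$
\end{Lm}
{\it Proof.} We may assume that the energies converge to a finite limit $E_\infty$. Let $R=2mL$. Let $\omega$ be one of the forms $\omega_i,\omega_i'$, with degree $j$ and associated constant form $\gamma$.

The form $g^\natural\omega$ is periodic and locally in $L^{n/j}$. By Lemma \ref{forms} it is closed in $\B_R$, hence everywhere. Almost every coordinate $j$ torus in $\T^m$ misses the singular set, and by (\ref{cohom}) the forms $g^\natural\omega$ and $\gamma$ have the same integral over it. So the mean value of $g^\natural\omega$ is $\gamma$. As $n/j>1$, Hodge theory on $\T^m$ gives
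$$
g^\natural\omega\ =\ \gamma+d\alpha^0\ ,
$$
where $\alpha^0\in W^{1,n/j}_{loc}$ is periodic and does not depend on $L$.

By \cite{IL}, there is a bounded linear operator $\mathcal T$ from $L^{n/j}$ forms to $W^{1,n/j}$ forms on $\B_R$ with $d\mathcal T\xi=\xi$ for closed $\xi$. By scaling, $\|\nabla\mathcal T\xi\|_{L^{n/j}}\leq c\|\xi\|_{L^{n/j}}$, with $c$ independent of $R$. Put
$$
\alpha\ =\ \alpha^0+\mathcal T\big(v_l^\natural\omega-g^\natural\omega\big)\ ,\qquad\mbox{so that}\qquad v_l^\natural\omega=\gamma+d\alpha\ .
$$
By Lemma \ref{forms}(b) and Rellich's theorem, $\alpha\to\alpha^0$ in $L^{n/j}(\B_R)$ as $l\to\infty$.

Fix a large $l$. Let $\alpha_i,\alpha_i'$ be these primitives for $\omega_i,\omega_i'$, and let $\Lambda$ and $\Xi$ be associated with $v_l$. By (\ref{Lam}) and Lemma \ref{forms}(a), the function
$$
\Gamma\ =\ \Lambda+\sum_i\big(|\alpha_i|+|\nabla\alpha_i|\big)^{n/j_i}+\sum_i\big(|\alpha_i'|+|\nabla\alpha_i'|\big)^{n/j_i'}
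$$
satisfies $\int_{\B_R}\Gamma\,dx\leq c(L^m+E_\infty)$. By Lemma \ref{forms}(c), the $W^{1,1}$ form
$$
\Theta\ =\ \Xi-\sum_i\big(\alpha_i\wedge v_l^\natural\omega_i'+(-1)^{j_i}\gamma_i\wedge\alpha_i'\big)
$$
has $d\Theta=\sum\gamma_i\wedge\gamma_i'=dx_1\wedge\dots\wedge dx_{n+1}$.

For $z\in[0,1]^{n+1}\times[0,L]^{m-n-1}$, divide $z+([0,L]^{n+1}\times\{0\})$ into unit cubes. For almost every $z$, the primitives restrict to Sobolev forms on all $n$ faces $\sigma$, and Stokes' theorem holds for $\Theta$ on every cube. By Fubini's theorem we can choose such a $z$ with
\begin{equation}\label{slice}
\sum_\sigma\Gamma_\sigma\ \leq\ cL^{n+1-m}(L^m+E_\infty)\ ,\qquad\mbox{where }\ \Gamma_\sigma=\int_\sigma\Gamma\,d\HF^n\geq1\ .
\end{equation}
The cochain $b(\sigma)=\int_\sigma\Theta$ has $\delta b=1$. As in Rivi\`ere's estimate of the Hopf invariant \cite{Ri}, we use the embedding $W^{1,n/j_i}(\sigma)\subset L^{n/(j_i-1)}(\sigma)$ and the equality $(j_i-1)+j_i'=n$ to get
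$$
\int_\sigma|\alpha_i|\,|v_l^\natural\omega_i'|\,d\HF^n\ \leq\ c\,\Gamma_\sigma^{j_i/n}\,\Gamma_\sigma^{j_i'/n}\ =\ c\,\Gamma_\sigma^{(n+1)/n}\ .
$$
The other terms of $\Theta$ contribute at most $c\Gamma_\sigma$. Thus $|b(\sigma)|^{n/(n+1)}\leq c\Gamma_\sigma$, and Lemma \ref{branch} and (\ref{slice}) complete the proof.
\cqfd

\subsection{A Map with No Weak Approximation}
We now glue rescaled copies of $g$, as in the uniform boundedness principle of \cite{HL2}.

\begin{Th}\label{NO}
Suppose that $m>n$ and that a finite regular covering $\hat N$ of $N$ satisfies $(\mathrm F_n)$. Then there is a map $v\in W^{n,1}(\B^m,N)$ that belongs to every $W^{s,p}(\B^m,N)$ with $sp=n$ and is weakly approximable in none of them.
\end{Th}
{\it Proof.} Suppose first that $\hat N=N$. Fix $\Psi\in\mathcal C_c^\infty(\B,\R^m)$ with $\Psi(x)=8mx$ on $\B_{1/2}$. For smooth periodic $f$ and $L\geq1$, the chain rule and Fubini's theorem give
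$$
\int_{[-1/4,1/4]^m}\|f(L\Psi+z)\|_{W^{n,1}(\B)}\,dz\ \leq\ cL^n\|f\|_{W^{n,1}((0,1)^m)}\ .
$$
By density this also holds for $f=g$. So, for a suitable $z$ in this cube, the map $g_L=g(L\Psi+z)$ has $\|g_L-y_0\|_{W^{n,1}(\B)}\leq cL^n$. It equals $y_0$ near $\p\B$.

Let $L_i=2^{4^i}$, and define $r_i$ by $r_i^{m-n}L_i^n=2^{-i}$. The $r_i$ are summable, so $\B$ contains disjoint balls $\B_{r_i}(x_i)$ for all $i\geq i_0$. Let $v(x)=g_{L_i}((x-x_i)/r_i)$ on these balls, and $v=y_0$ elsewhere. Then $\|v-y_0\|_{W^{n,1}}\leq c\sum2^{-i}$, and $v\in W^{s,p}$ by (\ref{GN}).

Let smooth maps $v_l$ converge a.e. to $v$. On a ball inside $\B_{r_i}(x_i)$, the map $v$ is a copy of $g|\B_{3mL_i}$, scaled by the factor $r_i/(8mL_i)$. By Lemma \ref{log}, for every large $i$,
$$
\liminf_{l\to\infty}E(v_l,\B)\ \geq\ \frac1c\Big(\frac{r_i}{L_i}\Big)^{m-n}L_i^m\log L_i\ =\ \frac{2^i\log2}c\ .
$$
So the $v_l$ are unbounded in $W^{s,p}$, by (\ref{GN}).

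In the general case, let $\hat v$ be the map just constructed for $\hat N$. Its projection $v$ to $N$ is in $W^{n,1}$, since $W^{n,1}\cap L^\infty$ is stable under composition with smooth maps. Suppose that smooth maps $v_l$ converge a.e. to $v$ with bounded energy. By Lemma \ref{lift} their lifts have bounded energy, so a subsequence of the lifts converges a.e. to a finite energy lift $\hat v'$ of $v$. Since $n>1$, both $\hat v$ and $\hat v'$ have continuous representatives on almost every line. The deck transformation taking $\hat v'(x)$ to $\hat v(x)$ is therefore constant along almost every line, and hence a.e. constant. Composing the lifts with it, we approximate $\hat v$ by smooth maps of bounded energy, which is impossible.
\cqfd

\subsection{The First Relation in Cohomology}
\begin{Th}\label{FR}
Suppose that $\Pi_1(N)$ is finite, $n=sp\geq2$ is an integer, and $m>n$. Weak density in $W^{s,p}(\B^m,N)$ holds if $n<n_0$ and fails if $n=n_0$.
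\end{Th}
{\it Proof.} The manifold $\tilde N$ is compact and simply connected, so its homotopy groups are finitely generated. We use its Sullivan minimal model $(\bigwedge V,d)$, see \cite{FHT}. This is a free graded commutative algebra on generators of degree at least $2$, with cohomology $H^*(\tilde N;\Q)$. The differential of each generator is decomposable, and $V^k\simeq\mathrm{Hom}(\Pi_k(\tilde N),\Q)$. The dual of the rational Hurewicz homomorphism sends the class of a cocycle to its linear part.

Let $k$ be the least degree with $d|V^k\neq0$, or $k=\infty$ if $d=0$. There are no nonzero coboundaries in degrees at most $k$, while the nonzero elements of $dV^k$ are relations of degree $k+1$ among the generators of lower degree. So $k=n_0$. If $n<n_0$, every element of $V^n$ is a cocycle, and the rational Hurewicz homomorphism is injective in degree $n$. Then $(\mathrm H_n)$ holds and Theorem \ref{WD} applies.

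Let $n=n_0$. By Theorem \ref{NO}, it suffices to verify $(\mathrm F_n)$ for $\tilde N$. Choose a homogeneous basis $y_1,\dots,y_r$ of $V^{<n}$ representing integral classes, and a nonzero $P\in dV^n$. Then $P$ is a decomposable polynomial in the $y_a$, of degree $n+1$. Write $P=\sum x_ix_i'$, where $x_i,x_i'$ are homogeneous polynomials in the $y_a$ of degrees at least $2$. If closed forms $\omega_i,\omega_i'$ represent $x_i,x_i'$, then $\sum\omega_i\wedge\omega_i'$ is exact.

Next we define an algebra homomorphism $\phi:\bigwedge V^{<n}\to H^*(\T^{n+1};\Q)$ with $\phi(P)\neq0$. Choose a monomial $y_1^{k_1}\cdots y_r^{k_r}$ that occurs in $P$. Partition the $n+1$ coordinates into blocks, with $k_a$ blocks of size $\deg y_a$ for each $a$. Let $\phi(y_a)$ be the sum of the volume forms of its blocks. The chosen monomial has nonzero image, since $k_a\leq1$ when $\deg y_a$ is odd. Any other monomial of the same degree contains some $y_a$ with exponent greater than $k_a$, and has image zero.

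It remains to realize a rescaling of $\phi$ by a map on $X$. Let $Y=\prod_aK(\Z,\deg y_a)$. The classes $y_a$ and $\phi(y_a)$ define maps $f:\tilde N\to Y$ and $h:\T^{n+1}\to Y$. The map $f$ induces isomorphisms of rational homotopy groups in degrees below $n$, and $\Pi_n(Y)=0$. Its homotopy fiber $F$ is therefore connected, with $\Pi_k(F)$ finite and abelian for $1\leq k\leq n-1$.

Replace $f$ by a fibration and lift $h$ over successive skeleta. A lift over the $1$ skeleton exists. Given a lift over the $k$ skeleton, with $k\leq n-1$, the obstruction to extending it is a cellular $k+1$ cochain with values in $\Pi_k(F)$. The coefficients are untwisted because $Y$ and $\tilde N$ are simply connected. For an integer $t\geq1$, the map $x\mapsto tx$ of the torus is cellular and multiplies $k+1$ cochains by $t^{k+1}$. So the obstruction vanishes once we precompose both $h$ and the lift with this map, with $t$ the order of $\Pi_k(F)$.

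After finitely many steps we obtain an integer $t\geq1$ and a map $g_0:X\to\tilde N$ with $f\circ g_0$ homotopic to $h(t\,\cdot)|X$. For this map, $\sum\gamma_i\wedge\gamma_i'$ represents $t^{n+1}\phi(P)\neq0$.
\cqfd

\begin{Co}\label{list}
Let $n=sp\geq2$ be an integer and $m>n$. If $N$ is $\sS^k$ or $\R\mathbb P^k$, then weak density in $W^{s,p}(\B^m,N)$ fails if and only if $k$ is even and $n=2k-1$. For $\mathbb{CP}^k$, $\mathbb{HP}^k$ and $\mathbb{OP}^2$, it fails if and only if $n=2k+1$, $n=4k+3$ and $n=23$ respectively. For a compact connected Lie group it always holds.
\end{Co}
{\it Proof.} For $\sS^1=\R\mathbb P^1$ we have $\Pi_n=0$. For the other odd dimensional spheres and real projective spaces, $n_0=\infty$. For the remaining spheres and projective spaces, $H^*(\tilde N;\Q)=\Q[y]/(y^e)$ with $\deg y$ even, so that $n_0=e\deg y-1$ is the listed value. The minimal model is generated by $y$ and one element of degree $n_0$. Hence $(\mathrm H_n)$ holds for every $n\neq n_0$, and Theorems \ref{WD} and \ref{FR} apply.

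Finally, a compact connected Lie group is finitely covered by the product of a torus and a compact simply connected group. By Hopf's theorem the second factor has $n_0=\infty$. So $(\mathrm H_n)$ holds for all $n\geq2$.
\cqfd

\begin{thebibliography}{BCDH}
\bibitem[Be1]{Be1} F. Bethuel, {\it The approximation problem for Sobolev maps between two manifolds}, Acta Math. 167 (1991).
\bibitem[Be2]{Be2} F. Bethuel, {\it A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces}, Invent. Math. 219 (2020).
\bibitem[BCDH]{BCDH} F. Bethuel, J.-M. Coron, F. Demengel and F. H\'elein, {\it A cohomological criterion for density of smooth maps in Sobolev spaces between two manifolds}, in Nematics, Kluwer, 1991.
\bibitem[BBM]{BBM} J. Bourgain, H. Brezis and P. Mironescu, {\it Lifting, degree, and distributional Jacobian revisited}, Comm. Pure Appl. Math. 58 (2005).
\bibitem[BPV1]{BPV1} P. Bousquet, A. Ponce and J. Van Schaftingen, {\it Density of smooth maps for fractional Sobolev spaces $W^{s,p}$ into $\ell$ simply connected manifolds when $s\geq1$}, Confluentes Math. 5 (2013).
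\bibitem[BPV2]{BPV2} P. Bousquet, A. Ponce and J. Van Schaftingen, {\it Strong density for higher order Sobolev spaces into compact manifolds}, J. Eur. Math. Soc. 17 (2015).
\bibitem[BM1]{BM1} H. Brezis and P. Mironescu, {\it Density in $W^{s,p}(\Omega;N)$}, J. Funct. Anal. 269 (2015).
\bibitem[BM2]{BM2} H. Brezis and P. Mironescu, {\it Gagliardo--Nirenberg inequalities and non-inequalities: the full story}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem[BN]{BN} H. Brezis and L. Nirenberg, {\it Degree theory and BMO, I}, Selecta Math. 1 (1995).
\bibitem[CO]{CO} G. Canevari and G. Orlandi, {\it Topological point singularities of manifold-valued maps and approximability by smooth maps}, arXiv:2605.28622.
\bibitem[D1]{D1} A. Detaille, {\it A complete answer to the strong density problem in Sobolev spaces with values into compact manifolds}, arXiv:2305.12589.
\bibitem[D2]{D2} A. Detaille, {\it An improved dense class in Sobolev spaces to manifolds}, arXiv:2402.17373.
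\bibitem[DV]{DV} A. Detaille and J. Van Schaftingen, {\it Analytical obstructions to the weak approximation of Sobolev mappings into manifolds}, arXiv:2412.12889.
\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, {\it Rational Homotopy Theory}, Springer, 2001.
\bibitem[Hj]{Hj} P. Haj\l asz, {\it Approximation of Sobolev mappings}, Nonlinear Anal. 22 (1994).
\bibitem[HL1]{HL1} F. Hang and F. H. Lin, {\it Topology of Sobolev mappings, II}, Acta Math. 191 (2003).
\bibitem[HL2]{HL2} F. Hang and F. H. Lin, {\it Topology of Sobolev mappings, III}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[HR]{HR} R. Hardt and T. Rivi\`ere, {\it Sequential weak approximation for maps of finite Hessian energy}, Calc. Var. Partial Differential Equations 54 (2015); arXiv:1305.7315.
\bibitem[IL]{IL} T. Iwaniec and A. Lutoborski, {\it Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. 125 (1993).
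\bibitem[MV]{MV} P. Mironescu and J. Van Schaftingen, {\it Lifting in compact covering spaces for fractional Sobolev mappings}, Anal. PDE 14 (2021).
\bibitem[PR]{PR} M. R. Pakzad and T. Rivi\`ere, {\it Weak density of smooth maps for the Dirichlet energy between manifolds}, Geom. Funct. Anal. 13 (2003).
\bibitem[Ri]{Ri} T. Rivi\`ere, {\it Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. 6 (1998).
\bibitem[SU]{SU} R. Schoen and K. Uhlenbeck, {\it Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983).
\end{thebibliography}
\end{document}
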